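\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Unique continuation and adjoints]{Unique continuation does not pass to the adjoint of an elliptic operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the elliptic differential expression
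\[
L=\Delta^6+(x\cdot\nabla)^{10}+(1-|x|^2)^{15}(x\cdot\nabla)^{11}
\]
on $\R^n$, $n\ge2$, together with its formal adjoint $L^t$. We show that $L^t$ has the strong unique continuation property at every point, and keeps it under all perturbations of order at most $8$ with bounded coefficients. On the other hand, for a suitable real potential $V\in C_c^\infty(\R^n)$ the equation $(L+V)u=0$ has a smooth solution whose support is the closed unit ball.

Hence neither the weak nor the strong unique continuation property is inherited by the formal adjoint of an elliptic operator with smooth coefficients. This answers in the negative a question attributed to L.~Schwartz. The same conclusion holds for real scalar operators of every even order $\ge12$ and for first order elliptic systems. The uniqueness theorem is obtained from a Carleman estimate, which M\"obius transformations reduce to an inequality of Treves for operators with constant coefficients.
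\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $n\ge2$ and let $P$ be an elliptic differential operator on $\R^n$, scalar or a square system, with real $C^\infty$ coefficients. Its formal adjoint $P^t$ is defined by $\int Pu\cdot v\,dx=\int u\cdot P^tv\,dx$ for test functions $u,v$. This paper compares the unique continuation properties of the two members of the pair $\{P,P^t\}$.

We write $B(y,r)$ for the open ball with centre $y$ and radius $r$, and $B_r=B(0,r)$. A function $v$ is called \emph{flat} at $x_0$ if $\|v\|_{L^2(B(x_0,r))}=O(r^N)$ as $r\to0$ for every $N$. The operator $P$ has the \emph{weak unique continuation property} if, for every connected open set $\Omega\subset\R^n$, a solution of $Pv=0$ in $\Omega$ which vanishes on a nonempty open subset vanishes identically. It has the \emph{strong unique continuation property} if the same is true of every solution which is flat at one point of $\Omega$.

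Both properties hold if the coefficients are analytic, and for scalar operators of order two \cite{Aro57,Cor56}. The weak property holds under Calder\'on's conditions on the complex characteristics \cite{Cal58}, and for perturbations of $\Delta^m$ of order at most $3m/2$ (Protter \cite{Pro60}). Strong versions of the latter result, with various restrictions on the lower order terms, are given in \cite{CG99,CK10}. In general the weak property fails, as was shown by Cohen \cite{Coh60} and Pli\'s \cite{Pli61}; see also \cite{Hor75,Zui83}.

Each of the sufficient conditions just mentioned is satisfied by $P$ if and only if it is satisfied by $P^t$. This leads to the following question.
\begin{quote}
\emph{If an elliptic operator with smooth coefficients has the unique continuation property, does its formal adjoint have it too?}
\end{quote}
The conjecture that it does is attributed to the 1956 lectures of L.~Schwartz \cite{Sch56}. We have not seen these lectures, and follow the attribution in the work of Boo\ss-Bavnbek and his coauthors on Calder\'on projections (see \cite{BL09}, and also \cite{BLZ09,BDZZ}). There the question is considered mainly for solutions with zero Cauchy data on the whole boundary of a compact manifold. We treat the local question stated above, for which we know of no earlier answer. Our main result is the following.

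\begin{theorem}\label{th1.1}
For every $n\ge2$ there is a scalar differential operator $P$ on $\R^n$, with principal part $\Delta^6$ and real $C^\infty$ coefficients, such that $P^t$ has the strong unique continuation property, while $P$ does not have the weak unique continuation property.
\end{theorem}

Since $(P^t)^t=P$, the answer is negative for both notions of unique continuation. The operator is explicit up to a potential. Throughout the paper we put
\begin{equation}\label{1.1}
\rho(x)=1-|x|^2,\qquad E=x\cdot\nabla,\qquad L=\Delta^6+E^{10}+\rho^{15}E^{11}.
\end{equation}

\begin{theorem}\label{th1.2}
Let $n\ge2$ and let $L$ be given by \eqref{1.1}.

{\rm(i)} Let $\Omega\subset\R^n$ be open and connected, and let $v\in H^{12}_{\rm loc}(\Omega)$ satisfy
\begin{equation}\label{1.2}
|L^tv|\le C(x)\sum_{|\gamma|\le8}|\pa^\gamma v|\quad\text{a.e. in }\Omega
\end{equation}
with a locally bounded function $C(\cdot)$. If $v$ is flat at some point of $\Omega$, then $v=0$.

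{\rm(ii)} There are real functions $V,u\in C_c^\infty(\R^n)$ such that $(L+V)u=0$ and $\supp V\subset\supp u=\overline{B_1}$.
\end{theorem}

Theorem \ref{th1.1} follows with $P=L+V$. Note that by (i) the unique continuation property of $P^t$ is stable: it does not depend on any special or generic choice of the potential. Note also that $L^t-\Delta^6$ has order $11$, so that (i) lies outside the range $3m/2=9$ of Protter's theorem.

The difference between $L$ and $L^t$ can be described informally as follows. On a function which decays rapidly as $|x|\uparrow1$, the field $E$ acts like a large negative number $-\mu$. The lower order parts of $L$ and $L^t$ then act like $\mu^{10}(1-\rho^{15}\mu)$ and $\mu^{10}(1+\rho^{15}\mu)$, respectively. The second quantity is always large and separates the sixfold characteristic roots of $\Delta^6$. The first one vanishes on a curve, along which a solution can be passed from one spherical harmonic to the next. The use of two competing lower order terms to destroy uniqueness goes back to Pli\'s \cite{Pli61}; see \cite{Hor75,Zui83}. Our contribution is to arrange the competition so that it disappears under transposition, and to prove unique continuation for the transposed operator at all points.

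The example carries over to other orders and to systems.

\begin{corollary}\label{cor1.3}
Let $n\ge2$. Each of the following classes contains an operator $A$ on $\R^n$ with real $C^\infty$ coefficients such that $A^t$ has the strong unique continuation property and $Aw=0$ has a nonzero solution $w\in C_c^\infty$:

{\rm(i)} scalar operators with principal part $\Delta^m$, for any given $m\ge6$;

{\rm(ii)} first order elliptic systems.
\end{corollary}

In Section \ref{sec2} we introduce a class of operators which contains $L^t$ and is invariant under M\"obius transformations, and we recall the inequality of Treves. In Section \ref{sec3} we prove a Carleman estimate for this class and deduce Theorem \ref{th1.2}(i). Sections 4.1--4.3 contain the proof of Theorem \ref{th1.2}(ii), and Section 4.4 that of Corollary \ref{cor1.3}.

\section{Perturbations of $\Delta^6$ by polynomials in a vector field}\label{sec2}

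This section collects the tools for the Carleman estimate. The norm of $L^2(\R^n)$ is denoted by $\|\cdot\|$. For a polynomial $p(\zeta)$ we write $p^{(\alpha)}=\pa_\zeta^\alpha p$, and $p(\pa)$ is obtained by substituting $\pa_j$ for $\zeta_j$. The product $\zeta\cdot\zeta'$ on $\C^n$ is bilinear.

\subsection{Admissible operators and M\"obius transformations}
We consider operators given in the form
\begin{equation}\label{2.1}
M=\Delta^6+\sum_{j=0}^{11}c_j(x)\,(X+b)^j,
\end{equation}
where $X=X(x)\cdot\nabla$ is a real smooth vector field, which may have zeros, and $b$, $c_j$ are real smooth functions.

\begin{definition}\label{def2.1}
The operator \eqref{2.1} is called admissible if the following conditions hold in a neighbourhood of the origin:

{\rm(A1)} $|\nabla c_{11}|\le C|c_{11}|^{5/6}$;

{\rm(A2)} either $c_{11}(0)\ne0$, or $c_{10}(0)>0$ and $c_{11}(x)\,X(x)\cdot x\ge0$.
\end{definition}

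Let $\kappa$ be a M\"obius transformation, that is, a composition of similarities and inversions, considered away from its pole. Put
\[
J_\kappa=|\det\kappa'|^{1/n},\qquad T_\kappa u=J_\kappa^{n/2-6}\,u\circ\kappa .
\]
Then $\Delta^6T_\kappa=J_\kappa^{12}T_\kappa\Delta^6$. This is clear for similarities, and for the inversion it is the classical formula for the polyharmonic Kelvin transform (see e.g.\ \cite[Chapter 6]{GGS10}). Consequently
\begin{equation}\label{2.2}
M^\kappa:=J_\kappa^{12}\,T_\kappa MT_\kappa^{-1}
=\Delta^6+\sum_{j=0}^{11}J_\kappa^{12}\,(c_j\circ\kappa)\,(X^\kappa+b^\kappa)^j
\end{equation}
is again of the form \eqref{2.1}. Here $X^\kappa(x)=\kappa'(x)^{-1}X(\kappa(x))$ and $b^\kappa=b\circ\kappa-(n/2-6)X^\kappa\log J_\kappa$. Recall also that for $y_0\ne y_1$ there is a M\"obius transformation sending $y_0$ to $0$ and $y_1$ to $\infty$, and that its modulus is a constant multiple of $|x-y_0|/|x-y_1|$.

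\begin{lemma}\label{lem2.2}
For every $x_0\in\R^n$ there is a M\"obius transformation $\kappa$ such that $\kappa(0)=x_0$ and $(L^t)^\kappa$ is admissible.
\end{lemma}

\begin{proof}
Since $E^t=-E-n$, we have
\[
L^tv=\Delta^6v+(E+n)^{10}v-(E+n)^{11}(\rho^{15}v).
\]
By the Leibniz rule $L^t$ has the form \eqref{2.1} with $X=E$, $b=0$ and
\[
c_{11}=-\rho^{15},\qquad c_{10}=1-11n\rho^{15}-11E(\rho^{15}).
\]
The inequality in (A1) holds on bounded sets, and it is preserved locally by \eqref{2.2}. If $|x_0|\ne1$, then $c_{11}(x_0)\neq0$ and we take for $\kappa$ a translation.

Let $|x_0|=1$, so that $c_{10}(x_0)=1$. Let $\kappa=\Psi^{-1}$, where $\Psi(x_0)=0$ and $\Psi(-x_0)=\infty$. From $2x\cdot(x\mp x_0)=|x\mp x_0|^2-\rho(x)$ we obtain, at the point $x'=\Psi(x)\neq0$,
\[
\frac{X^\kappa(x')\cdot x'}{|x'|^2}=(E\log|\Psi|)(x)
=-\frac{\rho(x)}2\Bigl(\frac1{|x-x_0|^2}-\frac1{|x+x_0|^2}\Bigr).
\]
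For $x$ near $x_0$ this has the sign of $-\rho(x)$, which is the sign of $c_{11}(x)$. Thus (A2) holds.
\end{proof}

The weight in our Carleman estimate will be $\exp(\tau|x|^{-\eps})$. The function $|x|^{-\eps}$ is not convex, but in a suitable M\"obius chart it is convex up to a cubic error. With $e_n=(0,\dots,0,1)$ we fix
\[
\eps=\tfrac17,\qquad \ff(x)=|e_n+\eps x/2|^2=1+\eps x_n+\eps^2|x|^2/4 .
\]

\begin{lemma}\label{lem2.3}
There is a M\"obius transformation $\kappa_0$ such that $\kappa_0(0)=e_n$ and $|\kappa_0(x)|^{-\eps}=\ff(x)+O(|x|^3)$ as $x\to0$. In particular, $\nabla\log|\kappa_0|=-e_n$ at the origin.
\end{lemma}

\begin{proof}
Let $a_\pm=\pm\frac12-\frac\eps4$. Choose $\kappa_0$ with $|\kappa_0(x)|=|e_n-a_+x|/|e_n-a_-x|$ and $\kappa_0(0)=e_n$. Since $\log|e_n-ax|=-ax_n+a^2(|x|^2/2-x_n^2)+O(|x|^3)$, we get
\[
-\log|\kappa_0(x)|=x_n+\tfrac\eps2\bigl(|x|^2/2-x_n^2\bigr)+O(|x|^3).
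\]
It remains to multiply by $\eps$ and exponentiate.
\end{proof}

\subsection{The inequality of Treves}
The next lemma is due to Treves \cite{Tre59}; see also \cite[Section 17.2]{Hor}. We include the short proof because the independence of the constant from the polynomial is essential for us.

\begin{lemma}\label{lem2.4}
There is $C=C(n)$ such that for all polynomials $p$ of degree at most $12$, all $\lambda>0$ and all $w\in C_c^\infty(\R^n)$,
\begin{equation}\label{2.3}
\sum_\alpha\lambda^{|\alpha|/2}\|e^{\lambda\ff}p^{(\alpha)}(\pa)w\|\le C\,\|e^{\lambda\ff}p(\pa)w\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=e^{\lambda\ff}w$ and $A_j=\pa_j-\lambda\pa_j\ff$, so that $e^{\lambda\ff}p(\pa)w=p(A)f$. The $A_j$ commute with each other, and $[A_j^*,A_k]=\eps^2\lambda\delta_{jk}$. Let $\bar p$ be the polynomial with the conjugate coefficients. Moving all factors $A_j^*$ in $\bar p(A^*)p(A)$ to the right gives
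\[
\|p(A)f\|^2=\sum_\gamma\frac{(\eps^2\lambda)^{|\gamma|}}{\gamma!}\,\|\bar p^{(\gamma)}(A^*)f\|^2 .
\]
Apply this identity also to $p^{(\alpha)}$ and compare the two sums term by term. This yields $(\eps^2\lambda)^{|\alpha|}\|p^{(\alpha)}(A)f\|^2\le12!\,\|p(A)f\|^2$.
\end{proof}

\subsection{Freezing the vector field}
We have to compare $(X+b)^j$ with its frozen version also at frequencies where the symbol of $X$ is small.

\begin{lemma}\label{lem2.5}
Let $X_0=X(0)\cdot\nabla$. Then
\[
(X+b)^j=X_0^j+\sum_{i<j,\ i+|\gamma|\le j}g_{j,i,\gamma}(x)\,\pa^\gamma X_0^i,
\]
where $g_{j,i,\gamma}$ is smooth and vanishes at the origin to order at least $i+2|\gamma|-j$ (there is no condition if this number is $\le0$). If $X$ and $b$ range over bounded sets in $C^\infty$, then so do the $g_{j,i,\gamma}$.
\end{lemma}

\begin{proof}
Write $X+b=X_0+\sum_kd_k\pa_k+b$ with $d_k(0)=0$. To a term $g\,\pa^\gamma X_0^i$ in which $g$ vanishes at the origin to order at least $N$ assign the weight $i+2|\gamma|-N$. By the Leibniz rule, multiplication on the left by $X_0$, $d_k\pa_k$ or $b$ turns this term into a sum of terms for which both the weight and the order $i+|\gamma|$ have grown by at most one. The exponent $i$ grows only when $X_0$ is moved past $g$ without differentiating it. The statement follows by induction on $j$.
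\end{proof}

\section{Strong unique continuation for the adjoint operator}\label{sec3}

In Sections 3.1 and 3.2, $M$ is an admissible operator. We fix $r_0\in(0,1)$ so small that on $\overline{B_{3r_0}}$ the coefficients are smooth, (A1) holds, and either $c_{11}\ne0$ everywhere, or $c_{10}>0$ and $c_{11}(x)X(x)\cdot x\ge0$ everywhere. For parameters $\tau,R\ge1$ we put
\[
\|u\|_\tau=\|\exp(\tau|x|^{-\eps})u\|,\qquad \delta(y)=R\,\tau^{-1/2}|y|^{1+\eps/2}.
\]

\subsection{Estimates on small balls}

\begin{proposition}\label{pr3.1}
There is a constant $C_0$, and for each $R\ge1$ there are constants $C_R$, $\tau_R$, with the following property. Let $\tau\ge\tau_R$, $0<|y|\le r_0$ and $u\in C_c^\infty(B(y,\delta(y)))$. Then
\begin{equation}\label{3.1}
\tau\sum_{|\gamma|\le8}\|\pa^\gamma u\|_\tau\le C_R\|Mu\|_\tau ,
\end{equation}
and for every $\chi\in C_c^\infty(\R^n)$
\begin{equation}\label{3.2}
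\|[M,\chi]u\|_\tau\le\frac{C_0}R\,\Bigl(\max_{1\le|\alpha|\le12}\delta(y)^{|\alpha|}\sup|\pa^\alpha\chi|\Bigr)\|Mu\|_\tau .
\end{equation}
\end{proposition}

\begin{proof}
No constant below depends on $y$, $\tau$ or $u$. Constants denoted by $C$ do not depend on $R$ either, whereas those implicit in $\lesssim$ may. We always assume $\tau$ large in terms of $R$.

\emph{Step 1. Change of variables.} Put $r=|y|$ and $\lambda=\tau r^{-\eps}\ge\tau$, so that $\delta(y)=Rr\lambda^{-1/2}$. Let $\kappa=rO\kappa_0$, where $O$ is an orthogonal matrix with $rOe_n=y$. Then $J_\kappa=r\omega$ with $\omega=J_{\kappa_0}$, and \eqref{2.2} gives
\[
M^\kappa=\Delta^6+\sum_{j=0}^{11}a_j\,(X_y+b_y)^j,\qquad a_j=r^{12-j}\omega^{12}\,c_j\circ\kappa,
\]
where $X_y=rX^\kappa$ and $b_y=rb^\kappa$. On a fixed ball about the origin, $a_j$, $X_y$ and $b_y$ are bounded in $C^\infty$ uniformly in $y$. The function $w=T_\kappa u$ is supported in the ball $U=B(0,CR\lambda^{-1/2})$. By Lemma \ref{lem2.3},
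\begin{equation}\label{3.3}
\bigl|\tau|\kappa(x)|^{-\eps}-\lambda\ff(x)\bigr|\le CR^3\lambda^{-1/2}\le1,\qquad x\in U.
\end{equation}

Let $(M^\kappa)^{(\alpha)}$ be the operator obtained by differentiating the full symbol of $M^\kappa$, so that $M^\kappa(fw)=\sum_\alpha\pa^\alpha f\,(M^\kappa)^{(\alpha)}w/\alpha!$. We shall prove
\begin{align}
\lambda\sum_{|\gamma|\le8}\|e^{\lambda\ff}\pa^\gamma w\|&\lesssim\|e^{\lambda\ff}M^\kappa w\|,\label{3.4}\\
\sum_\alpha\lambda^{|\alpha|/2}\|e^{\lambda\ff}(M^\kappa)^{(\alpha)}w\|&\le C\|e^{\lambda\ff}M^\kappa w\|.\label{3.5}
\end{align}
These imply the proposition. Indeed, by \eqref{3.3} the norms $\|e^{\lambda\ff}M^\kappa w\|$ and $\|e^{\lambda\ff}[M^\kappa,\chi\circ\kappa]w\|$ agree, up to a factor $C$, with $r^6\|Mu\|_\tau$ and $r^6\|[M,\chi]u\|_\tau$. Moreover $\|\pa^\gamma u\|_\tau\le Cr^{6-|\gamma|}\sum_{|\alpha|\le|\gamma|}\|e^{\lambda\ff}\pa^\alpha w\|$. So \eqref{3.4} gives \eqref{3.1}. If $A$ denotes the maximum in \eqref{3.2}, then on $U$
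\[
|\pa^\alpha(\chi\circ\kappa)|\le CA(\lambda^{1/2}/R)^{|\alpha|}\le CAR^{-1}\lambda^{|\alpha|/2},\qquad 1\le|\alpha|\le12,
\]
and so \eqref{3.5} gives \eqref{3.2}.

\emph{Step 2. The frozen symbol.} Put
\[
z=X_y(0)\cdot\zeta,\qquad p_1(\zeta)=\sum_{j=0}^{11}a_j(0)z^j,\qquad p(\zeta)=(\zeta\cdot\zeta)^6+p_1(\zeta).
\]
By Lemma \ref{lem2.5}, applied to $X_y+b_y$, we have $M^\kappa-p(\pa)=\sum_lg_l(x)q_l(\pa)$, where the pairs $(g_l,q_l)$ are
\begin{equation}\label{3.6}
\bigl(a_j-a_j(0),\ z^j\bigr)\qquad\text{and}\qquad\bigl(a_jg_{j,i,\gamma},\ \zeta^\gamma z^i\bigr),\quad i<j .
\end{equation}
For a polynomial $q$ let $\wt q(\zeta)=\sum_\alpha\lambda^{|\alpha|/2}|q^{(\alpha)}(\zeta)|$, and let
\[
\Theta(\zeta)=\sum_l\sup_U|g_l|\;\wt q_l(\zeta).
\]
We claim that
\begin{equation}\label{3.7}
\lambda|\zeta|^8\lesssim\wt p(\zeta),\qquad\Theta(\zeta)\lesssim\lambda^{-1/6}\,\wt p(\zeta)
\qquad\text{for }\zeta\in-\eps\lambda e_n+\sqrt{-1}\,\R^n .
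\end{equation}

For such $\zeta$ one has $|\zeta|\ge\eps\lambda$ and $|\zeta\cdot\zeta|\ge|\zeta|^2-2\eps^2\lambda^2$. If $|\zeta|\ge2\eps\lambda$, then $|p(\zeta)|\gtrsim|\zeta|^{12}$ and $\Theta\lesssim|\zeta|^{11}$, and \eqref{3.7} follows. Assume from now on that $\eps\lambda\le|\zeta|\le2\eps\lambda$, and put
\[
Z=|z|+\lambda^{1/2}\lesssim\lambda,\qquad m=\sup_U|c_{11}\circ\kappa|,\qquad \Lambda=\lambda^9+\lambda^{3/2}|p_1(\zeta)|^{5/6}.
\]
For $q=\zeta^\gamma z^i$ we have $\wt q\lesssim\lambda^{|\gamma|}Z^i$. Lemma \ref{lem2.5} gives $\sup_U|g_{j,i,\gamma}|\lesssim\lambda^{(j-i)/2-|\gamma|}$. Hence each pair in \eqref{3.6} contributes to $\Theta$ at most a constant times $\lambda^{1/2}Z^{j-1}\sup_U(|a_j|+|\nabla a_j|)$. The last supremum is $\lesssim r^2$ for $j\le10$, and by (A1) it is $\lesssim rm^{5/6}$ for $j=11$. The same bounds apply to the terms of $\lambda^{1/2}\nabla p_1$. Thus
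\begin{equation}\label{3.8}
\Theta+\lambda^{1/2}|\nabla p_1|\lesssim\lambda^{1/2}\bigl(r^2Z^9+rm^{5/6}Z^{10}\bigr).
\end{equation}
We next show that
\begin{equation}\label{3.9}
\Theta+\lambda^{1/2}|\nabla p_1|\lesssim\lambda^{-1/6}\Lambda .
\end{equation}
If $|z|\le\lambda^{1/2}$, the right side of \eqref{3.8} is $\lesssim\lambda^{11/2}$, and \eqref{3.9} is clear. Let $|z|>\lambda^{1/2}$. Then
\[
p_1=\omega(0)^{12}r^2z^{10}\bigl(c_{10}(y)+c_{11}(y)z/r+O(\lambda^{-1/2})\bigr).
\]
Here
\begin{equation}\label{3.10}
|c_{10}(y)+c_{11}(y)z/r|\gtrsim1+|c_{11}(y)z|/r .
\end{equation}
In the first case of (A2) this holds because $|z|/r$ is large. In the second case we use $\nabla\log|\kappa|(0)=-e_n$, which gives $X_y(0)\cdot e_n=-X(y)\cdot y/r$. Therefore
\[
c_{11}(y)\re z=\eps\lambda\,c_{11}(y)\,X(y)\cdot y/r\ge0,
\]
and the square of the left side of \eqref{3.10} is at least $c_{10}(y)^2+|c_{11}(y)z/r|^2$.

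By (A1) the function $|c_{11}|^{1/6}$ is Lipschitz, so $m\lesssim|c_{11}(y)|+r^6\lambda^{-3}$. Together with \eqref{3.10} this yields $|p_1|\gtrsim r^2Z^{10}+rmZ^{11}$. Since
\[
r^2Z^9\le(r^2Z^{10})^{5/6}Z^{2/3},\qquad rm^{5/6}Z^{10}\le(rmZ^{11})^{5/6}Z^{5/6},
\]
the right side of \eqref{3.8} is $\lesssim\lambda^{4/3}|p_1|^{5/6}$. This proves \eqref{3.9}.

To obtain \eqref{3.7} it remains to show that $\Lambda\lesssim\wt p$. The derivatives of order six of $(\zeta\cdot\zeta)^6$ have no common zero in $\C^n\setminus\{0\}$. Indeed, by Euler's identity $(\zeta\cdot\zeta)^6$ would vanish to order seven at such a point, whereas the gradient of $\zeta\cdot\zeta$ is nonzero there. By homogeneity the sum of their moduli is at least $c|\zeta|^6$. The derivatives of order six of $p_1$ are $O(\lambda^5)$. Hence $\lambda^9\lesssim\wt p$. Further, $|\nabla(\zeta\cdot\zeta)^6|=12|\zeta\cdot\zeta|^5|\zeta|$, and Young's inequality gives $\lambda^{3/2}|p|^{5/6}\le\lambda^9+|p|$. Therefore
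\[
\Lambda\le\lambda^9+\lambda^{3/2}|\zeta\cdot\zeta|^5+\lambda^{3/2}|p|^{5/6}
\lesssim\wt p+\lambda^{1/2}|\nabla p_1| .
\]
By \eqref{3.9} the last term can be absorbed in the left side. The claim \eqref{3.7} is proved.

\emph{Step 3. Conclusion.} Let $S$ be the left side of \eqref{2.3} for the present $p$ and $w$, and let
\[
S'=\sum_{l}\sum_\alpha\lambda^{|\alpha|/2}\|e^{\lambda\ff}g_l\,q_l^{(\alpha)}(\pa)w\|.
\]
On $U$ the function $\lambda\ff$ differs from $\lambda(1+\eps x_n)$ by at most $CR^2$. After conjugation by $e^{\eps\lambda x_n}$, an operator $q(\pa)$ becomes the Fourier multiplier $q(\sqrt{-1}\,\xi-\eps\lambda e_n)$. So Plancherel's theorem and \eqref{3.7} give
\begin{equation}\label{3.11}
\lambda\sum_{|\gamma|\le8}\|e^{\lambda\ff}\pa^\gamma w\|\lesssim S,\qquad S'\lesssim\lambda^{-1/6}S .
\end{equation}
By Lemma \ref{lem2.4}, $S\le C\|e^{\lambda\ff}M^\kappa w\|+CS'$ with $C=C(n)$. For $\tau\ge\tau_R$ it follows that $S'\le S\le2C\|e^{\lambda\ff}M^\kappa w\|$. Now \eqref{3.4} follows from \eqref{3.11}, and \eqref{3.5} holds because its left side is at most $S+S'$.
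\end{proof}

\subsection{The Carleman estimate}

\begin{proposition}\label{pr3.2}
Let $M$ be admissible. Then there are $C,\tau_0$ such that
\begin{equation}\label{3.12}
\tau\sum_{|\gamma|\le8}\|\pa^\gamma u\|_\tau\le C\|Mu\|_\tau,\qquad u\in C_c^\infty(B_{r_0}\setminus\{0\}),\quad\tau\ge\tau_0 .
\end{equation}
\end{proposition}

\begin{proof}
If $\tau$ is large in terms of $R$, then $\delta(\cdot)$ has Lipschitz constant at most $1/10$ on $B_{2r_0}$. The Whitney construction (see \cite[Section 1.4]{Hor}) provides points $y_k$ with $0<|y_k|\le r_0$ and a locally finite partition of unity $\chi_k\in C_c^\infty(B(y_k,\delta(y_k)))$ on $B_{r_0}\setminus\{0\}$ with the following properties. Each of the balls meets a bounded number of the others, intersecting balls have comparable radii, and $|\pa^\alpha\chi_k|\le C_\alpha\delta(y_k)^{-|\alpha|}$. None of these bounds depends on $R$ or $\tau$.

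Put $u_k=\chi_ku$ and $S^2=\sum_k\|Mu_k\|_\tau^2$, a finite sum. We have
\[
Mu_k=\chi_kMu+\sum_l[M,\chi_k]u_l,
\]
where only those $l$ occur whose ball meets the $k$th ball. By \eqref{3.2}, $S\le C\|Mu\|_\tau+CR^{-1}S$ with $C$ independent of $R$. We fix $R\ge 2C$ and obtain $S\le2C\|Mu\|_\tau$. Finally, \eqref{3.1} and the bounded overlap of the balls show that the left side of \eqref{3.12} is at most a constant times $S$.
\end{proof}

\subsection{Flat solutions}
We regard a spherical harmonic $Y$ of degree $\ell$ as a function on $\R^n\setminus\{0\}$ which is homogeneous of degree zero. For radial $f$ one has $|x|^2\Delta(fY)=Y(E-\ell)(E+\ell+n-2)f$, and by iteration
\begin{equation}\label{3.13}
|x|^{12}\Delta^6(fY)=Y\prod_{j=0}^5(E-2j-\ell)(E-2j+\ell+n-2)f .
\end{equation}

\begin{lemma}\label{lem3.3}
Let $v$ be of class $H^{12}$ and satisfy $|\Delta^6v|\le C\sum_{|\gamma|\le11}|\pa^\gamma v|$ in a neighbourhood of the origin.

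{\rm(i)} If $v$ is flat at $0$, then $\|v\|_{H^{12}(B_r)}\le C\exp(-cr^{-1/6})$ for small $r$, with some $c>0$.

{\rm(ii)} If $v$ vanishes on an open ball whose boundary contains $0$, then $v$ is flat at $0$.
\end{lemma}

\begin{proof}
The function $v$ solves a linear equation with principal part $\Delta^6$ and bounded coefficients. The standard interior estimate and scaling give, for small $r$,
\begin{equation}\label{3.14}
\sum_{|\gamma|\le12}r^{|\gamma|}\|\pa^\gamma v\|_{L^2(B_r)}\le C\|v\|_{L^2(B_{2r})}.
\end{equation}

(i) Let $\nu$ be large with $\nu-n/2\in\Z+\frac12$. We use the well-known estimate
\begin{equation}\label{3.15}
\sum_{|\gamma|\le12}\nu^{6-|\gamma|}\bigl\||x|^{|\gamma|-\nu}\pa^\gamma u\bigr\|\le C\bigl\||x|^{12-\nu}\Delta^6u\bigr\|,\qquad u\in C_c^\infty(\R^n\setminus\{0\})
\end{equation}
(cf.\ \cite{CG99}). To verify it, expand $|x|^{n/2-\nu}u$ in spherical harmonics and take the Fourier transform in $\log|x|$, with dual variable $\xi$. In \eqref{3.13} the field $E$ becomes the number $a=\nu-n/2+\sqrt{-1}\,\xi$. Put $N=\nu+|\xi|+\ell$. Then $|a-2j+\ell+n-2|\ge cN$. Also $|a-2j-\ell|\ge cN/\nu$, since this number is always at least $\frac12$, and is at least $cN$ when $N\ge4\nu$. So the product in \eqref{3.13} has modulus at least $c\nu^{-6}N^{12}\ge c\nu^{6-|\gamma|}N^{|\gamma|}$. As $|x|^{|\gamma|}\pa^\gamma$ is a combination, with bounded coefficients, of products of at most $|\gamma|$ of the fields $E$ and $x_i\pa_k-x_k\pa_i$, we obtain \eqref{3.15}.

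Let $r=\nu^{-6}$, and let $\chi\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$. By \eqref{3.14} all derivatives of $v$ of order at most $12$ are flat at $0$. So by approximation \eqref{3.15} holds for $u=\chi(\cdot/r)v$. For the finite quantity $S=\sum_{|\gamma|\le11}\||x|^{|\gamma|-\nu}\pa^\gamma v\|_{L^2(B_r)}$ we get
\[
\nu^{-5}S\le CrS+Cr^{-\nu}.
\]
For large $\nu$ the first term on the right is absorbed, and therefore $\|v\|_{L^2(B_{r/2})}\le C\nu^52^{-\nu}$. Since $\nu=r^{-1/6}$ runs through an arithmetic progression, (i) follows from this and \eqref{3.14}.

(ii) It suffices to show that for each $\eta>0$ one has $\|v\|_{L^2(B_r)}\le\eta\|v\|_{L^2(B_{2r})}$ for all small $r$. Otherwise there are $r_k\to0$ and multiples $v_k$ of $v(r_k\,\cdot)$ with $\|v_k\|_{L^2(B_2)}=1$ and $\|v_k\|_{L^2(B_1)}>\eta$. By \eqref{3.14} the $v_k$ are bounded in $H^{12}(B_1)$, and $\|\Delta^6v_k\|_{L^2(B_1)}=O(r_k)$. A subsequence converges in $L^2(B_1)$ to a nonzero solution of $\Delta^6v_\infty=0$ which vanishes on a half-ball. This contradicts the analyticity of $v_\infty$.
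\end{proof}

\begin{theorem}\label{th3.4}
Let $M$ be admissible. Let $v$ be of class $H^{12}$ and satisfy $|Mv|\le C\sum_{|\gamma|\le8}|\pa^\gamma v|$ near the origin. If $v$ is flat at $0$, then $v$ vanishes near $0$.
\end{theorem}

\begin{proof}
Fix a small $r_1<r_0/2$ and $\chi\in C_c^\infty(B_{2r_1})$ equal to $1$ on $B_{r_1}$. Since $\eps<1/6$, Lemma \ref{lem3.3}(i) shows that $\||x|^{-12}\pa^\gamma(\chi v)\|_\tau<\infty$ for $|\gamma|\le12$ and all $\tau$. Cutting off near the origin and mollifying, we see that \eqref{3.12} holds for $u=\chi v$. For large $\tau$ the contribution of $B_{r_1}$ to its right side is absorbed by the left side. What remains gives
\[
\tau\exp(\tau r_1^{-\eps})\|v\|_{L^2(B_{r_1})}\le C\exp(\tau r_1^{-\eps})\|M(\chi v)\|.
\]
Letting $\tau\to\infty$ we get $v=0$ in $B_{r_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.2}{\rm(i)}]
Let $v$ be flat at $x_0\in\Omega$ and take $\kappa$ from Lemma \ref{lem2.2}. Then $M=(L^t)^\kappa$ and $T_\kappa v$ satisfy the assumptions of Theorem \ref{th3.4}. Thus $v$ vanishes near every point at which it is flat. In particular, $\supp v\ne\Omega$.

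Suppose that $\supp v\neq\emptyset$. As $\Omega$ is connected, there is an open ball with closure in $\Omega$ which is disjoint from $\supp v$ and has a point $x_1\in\supp v$ on its boundary. By Lemma \ref{lem3.3}(ii), $v$ is flat at $x_1$. Hence $x_1\notin\supp v$, a contradiction.
\end{proof}

\begin{remark}
(i) The scheme of first improving flatness to exponential decay and then using a weight $\exp(\tau|x|^{-\eps})$ is that of Colombini, Grammatico and Tataru \cite{CGT06} and of Colombini and Koch \cite{CK10}. Such weights appear already in \cite{Pro60}. The combination of Treves' inequality with a partition of unity at the scale $\lambda^{-1/2}$ is also classical; cf.\ \cite[Section 17.2]{Hor}. The new point is the symbol estimate \eqref{3.7}, in which the terms of orders $10$ and $11$ improve the lower bound instead of being treated as errors.

(ii) For $L$ itself the coefficient $c_{11}=\rho^{15}$ has the opposite sign. The argument then breaks down only at \eqref{3.10}, and only at points of the unit sphere.
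\end{remark}

\section{Compactly supported solutions}\label{sec4}

In this section radial functions are written as functions of $t=\rho(x)$, so that $E=-2(1-t)\pa_t$. We write $O(h^\infty)$ for a quantity which is $O(h^N)$ for every $N$.

\subsection{Quasimodes on thin shells}
Let $s_0=-1/64$. Near $s_0$ the equation
\begin{equation}\label{4.1}
64\sigma^6-\sigma=15s
\end{equation}
has a smooth real solution $\sigma_0(s)$ with $\sigma_0(s_0)=1/4$. It satisfies $(384\sigma_0^5-1)\sigma_0'=15$, whence $\sigma_0'(s_0)=-24$. Fix $d>0$ such that $\sigma_0$ is smooth and
\begin{equation}\label{4.2}
\sigma_0'\le-20\quad\text{on}\quad I=[s_0-2d,\,s_0+2d].
\end{equation}

\begin{lemma}\label{lem4.1}
There is a real function $\sigma\in C^\infty(I\times[0,1])$ with $\sigma(s,0)=\sigma_0(s)$ and the following property. Let $Y$ be a spherical harmonic of large degree $\ell$, let $h=\ell^{-1/15}$, and let $f>0$ be a radial function on the shell $\{t=h+h^7s:\ s\in I\}$ such that
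\begin{equation}\label{4.3}
-Ef=\bigl(\ell+h^{-9}\sigma(s,h)\bigr)f .
\end{equation}
Then $L(fY)=\eta(s,h)fY$, where $\eta$ and each of its derivatives in $s$ are $O(h^\infty)$ uniformly on $I$.
\end{lemma}

\begin{proof}
Put $D=2(1-h-h^7s)h^2\pa_s+\sigma$. By \eqref{4.3}, $f^{-1}E(fg)=-h^{-15}(1+h^6D)g$ for radial $g$. Using \eqref{3.13} and $t^{15}=h^{15}(1+h^6s)^{15}$, we find that $|x|^{12}L(fY)=h^{-144}(Q1)fY$, where
\begin{align*}
Q={}&\prod_{j=0}^5\bigl(2+h^6D+2jh^{15}\bigr)\bigl(D+(2j+2-n)h^9\bigr)\\
&+(1-h-h^7s)^6\,h^{-6}\bigl[1-(1+h^6s)^{15}(1+h^6D)\bigr](1+h^6D)^{10}.
\end{align*}
The square bracket equals $-h^6(15s+D)$ up to terms divisible by $h^{12}$. Hence
\[
Q1=64\sigma^6-\sigma-15s+hG,
\]
where $G$ is a real polynomial in $s$, $h$, $\sigma$ and the derivatives of $\sigma$ in $s$.

Insert a formal series $\sigma=\sum_{i\ge0}\sigma_i(s)h^i$. The constant term of $Q1$ vanishes by \eqref{4.1}. For $i\ge1$ the coefficient of $h^i$ is $(384\sigma_0^5-1)\sigma_i$ plus an expression in $s$, $\sigma_0,\dots,\sigma_{i-1}$ and their derivatives. Since $384\sigma_0^5-1\neq0$ on $I$, we can choose real $\sigma_i\in C^\infty(I)$ so that all coefficients vanish. By Borel's lemma there is a smooth real function $\sigma$ with this Taylor series in $h$. Then $Q1$ is smooth and vanishes to infinite order at $h=0$, which gives the statement.
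\end{proof}

For large integers $k$ we now put
\[
\ell_k=\lfloor(6dk)^{5/2}\rfloor,\qquad h_k=\ell_k^{-1/15},\qquad t_k=h_k+s_0h_k^7,\qquad I_k=[t_{k+1},t_k].
\]
As $k\to\infty$, we have $\ell_{k+1}-\ell_k=(15d+o(1))h_k^{-9}$, and consequently
\begin{equation}\label{4.4}
h_k-h_{k+1}=(d+o(1))h_k^7,\qquad|I_k|=(d+o(1))h_k^7 .
\end{equation}
Thus for large $k$ the shell of Lemma \ref{lem4.1} with $\ell=\ell_k$ contains $I_k\cup I_{k-1}$. Let $f_k>0$ be a solution of \eqref{4.3} on this shell and let $\mu_k=-Ef_k/f_k$. We normalize these functions successively so that $f_{k+1}=f_k$ at the midpoint of $I_k$.

If $t=h_k+h_k^7s=h_{k+1}+h_{k+1}^7s'\in I_k$, then $s'=s+d+o(1)$ by \eqref{4.4}. So \eqref{4.2} gives, for large $k$,
\begin{equation}\label{4.5}
\mu_k-\mu_{k+1}=h_k^{-9}\bigl(-15d+\sigma_0(s)-\sigma_0(s')+o(1)\bigr)\ge4d\,h_k^{-9}\quad\text{on }I_k .
\end{equation}
In other words, the mode of lower degree grows faster towards the interior of the ball. Since $\pa_t\log f_k=\mu_k/(2-2t)$, it follows from \eqref{4.4} and \eqref{4.5} that, with some $c>0$,
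\begin{equation}\label{4.6}
\begin{aligned}
f_k&\le\exp(-ch_k^{-2})f_{k+1}&&\text{on the left quarter of }I_k,\\
f_{k+1}&\le\exp(-ch_k^{-2})f_k&&\text{on the right quarter of }I_k .
\end{aligned}
\end{equation}
Define $F=\max(f_k,f_{k+1})$ on $I_k$. This function is continuous and piecewise smooth for small $t>0$, because $F=f_k$ on both sides of $t_k$. Moreover $\pa_t\log F\ge t^{-15}/4$ for small $t$. Therefore
\begin{equation}\label{4.7}
F(t)=O(t^\infty),\qquad t\downarrow0 .
\end{equation}

\subsection{An approximate solution}
To divide by a real solution we need a lower bound for its gradient on its zero set. This will come from the choice of the spherical harmonics. Lower bounds for spherical harmonics play a similar role in \cite{DZZ08}. We denote by $\nabla_\theta$ the gradient on the unit sphere $\mathbb S^{n-1}$.

\begin{lemma}\label{lem4.2}
Let $K=n(n+3)+2$. There are real spherical harmonics $Y_k$ of degree $\ell_k$ such that, for all large $k$, $\sup|Y_k|\le\ell_k^n$ and
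\[
\Phi_k(\theta,a):=a|Y_k|+(1-a)|Y_{k+1}|+|a\nabla_\theta Y_k+(1-a)\nabla_\theta Y_{k+1}|\ge\ell_k^{-K}
\]
for all $\theta\in\mathbb S^{n-1}$ and $a\in[0,1]$.
\end{lemma}

\begin{proof}
Take a real orthonormal basis $\{\phi_{k,i}\}$ of the harmonics of degree $\ell_k$, multiplied by a constant so that $\sum_i\phi_{k,i}^2\equiv1$. Let $Y_k=\sum_i\xi_{k,i}\phi_{k,i}$ with independent standard Gaussian variables $\xi_{k,i}$. Write $\ell=\ell_k$. The number of basis elements is $O(\ell^{n-2})$ and $\sup|Y_k|^2\le\sum_i\xi_{k,i}^2$. So the event $\sup|Y_k|>\ell^n$ has probability $O(\ell^{-n-2})$. If neither this event nor the corresponding one for $k+1$ occurs, Bernstein's inequality shows that $\Phi_k$ has Lipschitz constant $O(\ell^{n+2})$.

Fix $\theta$. By rotation invariance, $Y_k(\theta)$ and the components of $\nabla_\theta Y_k(\theta)$ in an orthonormal frame are independent Gaussian variables. Their variances are $1$ and $\ell(\ell+n-2)/(n-1)\ge1$, respectively. Hence, for $0<a<1$,
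\[
\mathbb P\bigl(\Phi_k(\theta,a)\le2\ell^{-K}\bigr)\le\frac{C\,\ell^{-K(n+1)}}{a(1-a)} .
\]
Put $\omega=\ell^{-K-n-3}$. Let $\theta$ run through an $\omega$-net of the sphere with $O(\omega^{1-n})$ points, and let $a$ run through the numbers $(i+\frac12)\omega$, $0\le i<\omega^{-1}$. The probability that $\Phi_k\le2\ell^{-K}$ at one of these points is at most
\[
C\ell^{-K(n+1)}\omega^{-n}\log\ell=C\ell^{-2}\log\ell .
\]
All these probabilities are summable in $k$. By the Borel--Cantelli lemma, almost surely none of the events occurs for large $k$. Then $\Phi_k\ge2\ell^{-K}-C\ell^{n+2}\omega\ge\ell^{-K}$ everywhere.
\end{proof}

\begin{proposition}\label{pr4.3}
There is a real function $u_0\in C^\infty(B_1)$ such that $N:=|u_0|+|\nabla u_0|$ is positive in $B_1$, $N=O(\rho^\infty)$, and for all $\alpha$ and $i$
\begin{equation}\label{4.8}
|\pa^\alpha u_0|\le C_\alpha\,\rho^{-C_\alpha}N,\qquad|\pa^\alpha Lu_0|\le C_{\alpha,i}\,\rho^{i}N\qquad\text{in }B_1 .
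\end{equation}
\end{proposition}

\begin{proof}
Choose real functions $\chi_k\in C_c^\infty((t_{k+1},t_{k-1}))$ which are equal to $1$ on $[t_{k+1}+|I_k|/4,\ t_{k-1}-|I_{k-1}|/4]$ and satisfy $|\pa_t^i\chi_k|\le C_ih_k^{-7i}$. With a large $k_0$ put
\[
u_1=\sum_{k\ge k_0}\chi_kf_kY_k\in C^\infty(B_1).
\]
Fix $k\ge k_0$ and consider the shell $t\in I_k$, on which $\rho$ is comparable to $h=h_k$. Only the terms $k$ and $k+1$ are present there. Put $w=f_kY_k+f_{k+1}Y_{k+1}$. From \eqref{4.3} and Bernstein's inequality, from Lemma \ref{lem4.1}, and from \eqref{4.6} we obtain, respectively,
\[
|\pa^\alpha w|\le C_\alpha h^{-C_\alpha}F,\qquad \pa^\alpha Lw=O(h^\infty)F,\qquad\pa^\alpha(u_1-w)=O(h^\infty)F .
\]
Moreover,
\begin{gather*}
(\mu_k-\mu_{k+1})f_kY_k=-Ew-\mu_{k+1}w,\qquad(\mu_k-\mu_{k+1})f_{k+1}Y_{k+1}=Ew+\mu_kw,\\
f_k\nabla_\theta Y_k+f_{k+1}\nabla_\theta Y_{k+1}=\nabla_\theta w .
\end{gather*}
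We combine these identities with \eqref{4.5}, the bound $\mu_k=O(h^{-15})$ and Lemma \ref{lem4.2} for $a=f_k/(f_k+f_{k+1})$. This gives $|w|+|\nabla w|\ge ch^{C}F$ with constants independent of $k$. If $k_0$ is large, a bound of the same form holds for $u_1$. In view of \eqref{4.7}, $u_1$ has all the required properties in the region $0<\rho\le t_{k_0}$.

It remains to make $N$ positive in the rest of the ball. Let $\psi\in C_c^\infty(B_1)$ be real and equal to $1$ near $\{\rho\ge t_{k_0}\}$. The image of the smooth map
\[
B_1\ni x\mapsto\bigl(x\cdot\nabla u_1(x)-u_1(x),\,-\nabla u_1(x)\bigr)\in\R\times\R^n
\]
has measure zero. Take $(b_0,b)$ outside this image and put $u_0=u_1+\psi(x)(b_0+b\cdot x)$. Then $u_0$ and $\nabla u_0$ have no common zero in $\{\rho\ge t_{k_0}\}$. If $(b_0,b)$ is small, they have none in the compact set $\supp\psi\cap\{\rho\le t_{k_0}\}$ either. So $N>0$ in $B_1$. Outside $\supp\psi$ we have $u_0=u_1$, and on $\supp\psi$ the bounds \eqref{4.8} hold by compactness.
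\end{proof}

\subsection{Construction of the potential}
We correct $u_0$, without changing its zeros, so that the error becomes divisible by $u_0$.

\begin{proof}[Proof of Theorem \ref{th1.2}{\rm(ii)}]
Let $u_0$ and $N$ be as in Proposition \ref{pr4.3}. For $j\in\Z$ let $\cT^j$ be the space of real $g\in C^\infty(B_1)$ such that $|\pa^\alpha g|\le C_\alpha\rho^{-C_\alpha}N^j$ for all $\alpha$. Let $\cF^j\subset\cT^j$ consist of those $g$ for which $\pa^\alpha g=O(\rho^\infty)N^j$ for all $\alpha$. These spaces are stable under differentiation and under multiplication by real polynomials, and
\[
\cT^i\cT^j\subset\cT^{i+j},\qquad\cT^i\cF^j\subset\cF^{i+j}.
\]
By \eqref{4.8}, $u_0\in\cT^1$ and $Lu_0\in\cF^1$. With a constant $a\ge1$ put
\[
H=|\nabla u_0|^2+au_0^2,\qquad g=-\frac{Lu_0}{12!\,H^6}.
\]
Since $H\in\cT^2$ and $H\ge N^2/2$, we have $H^{-6}\in\cT^{-12}$ and $g\in\cF^{-11}$. Also
\[
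|gu_0^{11}|\le a^{-11/2}H^{-1/2}|Lu_0|\le\sqrt2\,a^{-11/2}\sup(|Lu_0|/N).
\]
We fix $a$ so large that the right side is at most $\frac12$, and define
\[
u=u_0+gu_0^{12}=u_0\,(1+gu_0^{11})\in\cT^1 .
\]

Expand $L(gu_0^{12})$ by the Leibniz rule. A term in which all twelve factors $u_0$ are differentiated arises only from $\Delta^6$, with exactly one derivative on each factor. These terms add up to $12!\,g|\nabla u_0|^{12}$. Every other term belongs to $u_0\cF^0$. Hence
\[
Lu\in\frac{H^6-|\nabla u_0|^{12}}{H^6}\,Lu_0+u_0\cF^0 .
\]
The numerator belongs to $u_0\cT^{11}$. Thus $Lu=u_0W$ with $W\in\cF^0$, and $(L+V)u=0$ in $B_1$ for
\[
V=-W/(1+gu_0^{11})\in\cF^0 .
\]
All derivatives of $V$ are $O(\rho^\infty)$. The same is true of $u$, since $N=O(\rho^\infty)$. So the extensions of $u$ and $V$ by zero are smooth on $\R^n$ and satisfy $(L+V)u=0$. In $B_1$ the functions $u$ and $u_0$ have the same zero set, which has no interior points because $N>0$. Therefore $\supp u=\overline{B_1}$.
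\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.1}]
Let $P=L+V$. By Theorem \ref{th1.2}(ii), $P$ does not have the weak unique continuation property. Every distributional solution of $P^tv=0$ is smooth by elliptic regularity and satisfies $|L^tv|=|Vv|$. So Theorem \ref{th1.2}(i) applies to it.
\end{proof}

\begin{remark}
Gluing modes where one of them is exponentially smaller than the next is the method of Cohen and Pli\'s \cite{Coh60,Pli61}, developed further in \cite{Hor75}. For non-elliptic operators with double characteristics, a delicate dependence of uniqueness in the Cauchy problem on a first order term was found by Treves \cite{Tre74}.
\end{remark}

\subsection{Higher orders and first order systems}
Let $P=L+V$ and $u$ be as above. A smooth function is flat at a point exactly when its Taylor series vanishes there. In particular, its derivatives are then flat as well.

\begin{proof}[Proof of Corollary \ref{cor1.3}]
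(i) Take $A=\Delta^{m-6}P$, so that $Au=0$ and $A^t=P^t\Delta^{m-6}$. Let $A^tv=0$ in a connected open set and let $v$ be flat at a point. Theorem \ref{th1.1} gives $\Delta^{m-6}v=0$. Hence $v$ is analytic, and so $v=0$.

(ii) Choose real symmetric matrices $\Gamma_1,\dots,\Gamma_n$ of some size $q$ with $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}I$. The Dirac operator $\mathcal D=\sum_j\Gamma_j\pa_j$ satisfies $\mathcal D^2=\Delta$ and $\mathcal D^t=-\mathcal D$. Write
\[
P=\Delta^6-\sum_{|\gamma|\le11}a_\gamma(x)\pa^\gamma,\qquad\pa^\gamma=Z_{\gamma,2}Z_{\gamma,3}\cdots Z_{\gamma,12},
\]
where each $Z_{\gamma,j}$ is one of $1,\pa_1,\dots,\pa_n$. On families $w=(w_{\gamma,j})$ of $\C^q$-valued functions, $|\gamma|\le11$, $1\le j\le12$, define
\begin{align*}
(Aw)_{\gamma,1}&=\mathcal Dw_{\gamma,1}-\sum_\alpha a_\alpha w_{\alpha,12},\\
(Aw)_{\gamma,j}&=\mathcal Dw_{\gamma,j}-Z_{\gamma,j}w_{\gamma,j-1},\qquad 2\le j\le12 .
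\end{align*}
The principal symbol of $A$ is block triangular, with the symbol of $\mathcal D$ on the diagonal. So $A$ is elliptic. Let $U$ be the product of $u$ and a nonzero vector of $\R^q$. Then $w_{\gamma,j}=Z_{\gamma,2}\cdots Z_{\gamma,j}\mathcal D^{12-j}U$ is a compactly supported solution of $Aw=0$, and $w_{0,12}=U\ne0$.

With $v_*=\sum_\gamma v_{\gamma,1}$, the system $A^tv=0$ reads
\begin{equation}\label{4.9}
\mathcal D^tv_{\gamma,j}=Z_{\gamma,j+1}^tv_{\gamma,j+1}\quad(1\le j\le11),\qquad\mathcal D^tv_{\gamma,12}=a_\gamma v_* .
\end{equation}
It implies $\Delta^6v_{\gamma,1}=(\pa^\gamma)^t(a_\gamma v_*)$, and summation over $\gamma$ gives $P^tv_*=0$. Suppose that $v$ is a solution in a connected open set and is flat at a point. Then $v_*=0$ by Theorem \ref{th1.1}. By \eqref{4.9}, $v_{\gamma,12}$ is harmonic, and being flat it vanishes. In the same way $v_{\gamma,11},\dots,v_{\gamma,1}$ vanish in turn.
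\end{proof}

\begin{remark}
(i) By a theorem of Malgrange \cite{Mal56}, the unique continuation property of $P^t$ implies that $P$ maps $C^\infty(\R^n)$ onto itself. In contrast, the equation $P^tv=u$ has no distributional solution in any neighbourhood of $\overline{B_1}$, since such a solution would give $\int u^2\,dx=\langle v,Pu\rangle=0$. Thus the failure of solvability discovered by Pli\'s \cite{Pli61} occurs even for an operator with the strong unique continuation property.

(ii) For real scalar operators of order two, both $P$ and $P^t$ always have the strong unique continuation property. We do not know whether Theorem \ref{th1.1} has an analogue for real scalar operators of orders $4$ to $10$.
\end{remark}

\end{document}
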